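\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amssymb,mathtools,hyperref}
\usepackage[T1]{fontenc}
\DeclareMathOperator{\Supp}{supp}
\DeclareMathOperator{\D}{div}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\def\RR{\mathbb{R}}
\def\DD{\mathbb{D}}
\def\p{\partial}
\def\ep{\epsilon}
\def\vr{\varrho}
\def\la{\lessapprox}
\def\cS{\mathcal{S}}
\def\cO{\mathcal{O}}
\def\cK{\mathcal{K}}
\def\cJ{\mathcal{J}}
\def\cH{\mathcal{H}}
\numberwithin{equation}{section}

\begin{document}

\title[Nonuniqueness in supercritical spaces]{Nonuniqueness for the 3D Euler equation in all supercritical Sobolev spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that uniqueness fails for the unforced 3D Euler equation in every supercritical Sobolev space. A single velocity field on $\RR^3$, smooth away from the origin, gives rise to a continuum of solutions that belong to $C([0,1];H^s)$ for all $s<\frac52$. The exponent is sharp, since uniqueness holds in $H^{\frac52}$. The solutions consist of infinitely many coaxial vortex rings, and they branch through a chain of triple encounters. No unstable vortex is used.
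\end{abstract}

\maketitle

\section{Introduction}

This paper concerns uniqueness for the three-dimensional Euler equation
\begin{equation}\label{eq:euler}
\begin{cases}
\p_t u+u\cdot\nabla u+\nabla p=0\\
\D u=0\\
u|_{t=0}=u_0
\end{cases}
\qquad (t,x)\in[0,T]\times\RR^3 .
\end{equation}
The problem is locally wellposed in $H^s$ for $s>\frac52$ \cite{KP}. Norm inflation was proved at $s=\frac52$ by Bourgain and Li \cite{BL}, and for all $0<s<\frac52$ by Luo \cite{Luo}. These theorems show that the $H^s$ norm of a solution is not controlled by that of the data. Luo remarks that in supercritical regimes one does not even expect the solution to be determined by the data. Our first result confirms this in the whole range.

\begin{theorem}\label{thm:main}
The 3D Euler equation \eqref{eq:euler} has nonunique solutions in $H^s(\RR^3)$ for every $s<\frac52$, in the following sense.

There exist a divergence-free $u_0\in C^\infty(\RR^3\setminus\{0\})$ with compactly supported vorticity, and a family $\mathcal F$ of solutions on $[0,1]$ with initial data $u_0$, such that:
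\begin{enumerate}
\item Every $u\in\mathcal F$ satisfies
\begin{equation}\label{eq:reg}
u\in C([0,1];W^{s,p}(\RR^3))\quad\text{for all $1<p<\infty$ and $0\le s<1+\tfrac3p$}.
\end{equation}
In particular $u\in C([0,1];H^s\cap C^\alpha)$ for all $s<\frac52$ and $\alpha<1$.
\item For every $0<\tau\le1$, the family contains a continuum of solutions that are distinct on $[0,\tau]$.
\end{enumerate}
Given $s<\frac52$ and $\ep>0$, one can also arrange that $|u(t)|_{H^s}\le\ep$ for all $u\in\mathcal F$ and $t\in[0,1]$.
\end{theorem}

The exponent is sharp: by Yudovich's argument \cite{Yud}, recalled in Section \ref{sec:proof}, there is at most one solution in $L^\infty_tH^{\frac52}$. Hence, for $s\ge0$, the space $C_tH^s(\RR^3)$ is a uniqueness class for \eqref{eq:euler} \emph{if and only if} $s\ge\frac52$.

\begin{remark}
The solutions have the following further properties.
\begin{itemize}
\item They are axisymmetric without swirl. At each time they are smooth in space except at one point of the axis.
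\item They conserve energy, and their vorticity is transported by the flow.
\end{itemize}
\end{remark}

Our second result is that none of these solutions can be discarded by requiring it to be a limit of smooth flows, ideal or viscous.

\begin{theorem}\label{thm:limit}
For every $u\in\mathcal F$ there are smooth data $u_0^n$ and viscosities $\nu_n\to0$, $\nu_n>0$, with the following property. The solutions with data $u_0^n$ of \eqref{eq:euler}, and of the unforced Navier-Stokes equation with viscosity $\nu_n$, are smooth on $[0,1]$. Both sequences converge to $u$ in $C([0,1];H^s)$ for all $s<\frac52$.
\end{theorem}

Thus the smooth solution map has no continuous extension to $u_0$, even with values in distributions, and even along solutions that stay small in $H^s$.

\subsection{Background}

Since \cite{Luo}, supercritical illposedness has been strengthened in several directions. Jeong, Mart\'inez-Zoroa and O\.za\'nski \cite{JMO} proved instantaneous loss of Sobolev regularity for \eqref{eq:euler}, and Chen and Xie \cite{CX} proved norm inflation in $L^p$, $2<p<3$, in the viscous case. The solutions in these works are unique in their class.

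Convex integration gives nonunique solutions of \eqref{eq:euler} in $C^\alpha$, $\alpha<\frac13$, even under the energy inequality \cite{DS,DRS}, and in $H^s$, $s<\frac12$ \cite{BMNV}. This is two derivatives below the Sobolev threshold.

A second line of work starts from Vishik's theorem \cite{Vis} for the forced 2D Euler equation. It led to nonunique Leray-Hopf solutions, first with a force \cite{ABC} and then without one \cite{HWY,HQSZ3}. The results closest to ours are the recent constructions of Choi \cite{Choi} and of Hou, Qin, Song and Zhang \cite{HQSZ1,HQSZ2} for the unforced 2D Euler equation; see also \cite{Coi}. They are formulated for vorticity in Lebesgue spaces. Viewed as flows in $\RR^3$, these solutions have infinite energy. Moreover, no planar example can reach $s\ge2$, because $H^2$ is a uniqueness class in the plane. To our knowledge, Theorem \ref{thm:main} is the first nonuniqueness result for the unforced equation \eqref{eq:euler} that reaches the critical Sobolev exponent.

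\subsection{Main ideas}

As in \cite{Pal,Choi,HQSZ1,HQSZ2}, an ambiguity travels from infinitely small scales to a fixed scale in finite time. This picture goes back to Lorenz \cite{Lor}. As in \cite{HQSZ2}, we obtain the solutions from finite truncations that are perturbed only at the finest scale.

The new difficulty is regularity. A small structure must evolve quickly in order to pass the ambiguity on, so it lives for a huge number of its own turnover times. If it is unstable, nothing controls the derivatives of its vorticity afterwards. We therefore use only stable structures, namely thin vortex rings, and we let \emph{free flight} do the amplification. A small change in the speed of a ring decides, after a long flight, whether it arrives in time for its next encounter. This resembles the nonuniqueness known for infinite systems of particles \cite{Lan,PL}.

To keep the rings smooth, we show that each core stays within a high power of its aspect ratio of an integrable flow. Expansions for thin rings, combined with Arnold's energy method, appear in \cite{DPMW,GS}. We take the coercivity of the energy from an idea of Yan and Yao \cite{YY}. What we add is a way of reaching arbitrary order for infinitely many rings at once, along the true trajectories of their centers.

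\subsection{Outline of construction}

The rings are coaxial and have radii $R_k=e^{-k^2}$. They come in pairs $A=k$, $B=k+1$, with $k$ even. Ring $A$ travels twice as fast as $B$ and overtakes it near a time $t_k$, where $t_k\to0$ as $k\to\infty$.

When two rings pass through each other, conservation of energy and impulse restores their speeds. If the next ring $C=k+2$ is present at the passage, however, then $A$ leaves with a slightly different speed. Ring $A$ goes on to play the role of $C$ for the next larger pair.

We choose the initial positions so that all these triple encounters take place. If the smallest ring of a truncation is displaced, it misses its encounter. The next ring $A$ then has the wrong speed and misses its own encounter, and so on up to the largest ring. In the limit the displacement disappears, while both histories survive.

\subsection{Further comments}

The datum is carefully tuned, and we make no claim about generic data. Its vorticity is unbounded, as it must be by the theory of swirl-free flows \cite{Dan}. In Theorem \ref{thm:limit} the data depend on the viscosity; we do not study the inviscid limit with $u_0$ fixed.

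\subsection*{Organization of the paper}
Section \ref{sec:pre} collects the tools, and Section \ref{sec:approx} defines the finite systems of rings. Section \ref{sec:pert} shows that the rings remain thin and smooth, uniformly in their number. Section \ref{sec:triple} analyzes a triple encounter. The theorems are proved in Section \ref{sec:proof}.

\section{Preliminaries}\label{sec:pre}

\subsection{Notations}
The norm of a space $X$ is $|\cdot|_X$, and $\langle\sigma\rangle=(1+\sigma^2)^{1/2}$. In the plane, $\DD_n$ is the closed disc of radius $n$ about the origin, $\nabla^\perp=(\p_2,-\p_1)$, and $\{f,g\}=\nabla^\perp f\cdot\nabla g$. We fix
\[
K_0(w)=-\tfrac1{2\pi}\log|w|,\qquad \Xi(w)=c\,e^{-1/(1-|w|^2)}\mathbf 1_{|w|<1},\qquad\Psi_0=K_0*\Xi,
\]
with $c$ chosen so that $\int\Xi=1$. We write $\nabla\Xi=-Ww$ and $\nabla\Psi_0=-\varpi w$. The functions $W$ and $\varpi$ are smooth and radial, $W>0$ for $|w|<1$, and $\varpi>0$ everywhere.

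The construction has one large parameter $k_0$. The constants in $\lesssim$, $\sim$ and $O(\cdot)$ are independent of $k_0$, of the ring indices, and of the parameters $N,b,\lambda,T$ introduced below. The symbol $o(1)$ denotes a quantity that tends to $0$ as $k_0\to\infty$, with the same uniformity.

\subsection{Axisymmetric flows}
We use the meridional coordinates $x=(z,y)$, $y=r^2/2$. For an axisymmetric flow without swirl, $\xi=\omega_\theta/r$ solves
\begin{equation}\label{eq:axi}
\p_t\xi+\{\psi,\xi\}=0,\qquad\psi(x)=\int G(x,x')\xi(x')\,dx',
\end{equation}
where
\[
G(x,x')=\frac{rr'}{2\pi}\int_0^\pi\frac{\cos\theta\,d\theta}{\sqrt{(z-z')^2+r^2+r'^2-2rr'\cos\theta}} .
\]
Expanding the integrand in powers of $\cos\theta$ gives, for $y'\le y/4$,
\begin{equation}\label{eq:far}
G(x,x')=\frac{y'}r\,g\Big(\frac{z'-z}r,\frac{y'}y\Big),\qquad|\p_\sigma^i\p_\upsilon^jg(\sigma,\upsilon)|\lesssim_{i,j}\langle\sigma\rangle^{-3-i-2j},
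\end{equation}
with $g(\sigma,0)=f(\sigma):=\frac12\langle\sigma\rangle^{-3}$. Note that $\int f=1$.

Near the diagonal we put, for small $e>0$ and $w,w'\in\DD_4$,
\[
K_e(w,w')=G\big((0,\tfrac12)+ew,\ (0,\tfrac12)+ew'\big),\qquad d=w-w'.
\]
In terms of Legendre functions, $G=\frac{\sqrt{rr'}}{2\pi}Q_{1/2}(1+\sigma)$ with $\sigma=\frac{(z-z')^2+(r-r')^2}{2rr'}$. The function $Q_{1/2}(1+\sigma)+\frac12P_{1/2}(1+\sigma)\log\sigma$ is analytic at $\sigma=0$. Hence
\begin{equation}\label{eq:near}
K_e=-\tfrac1{2\pi}\,\mathsf a\log\Big(e\sqrt{d_1^2+\mathsf m\,d_2^2}\Big)+\mathsf b,
\end{equation}
where $\mathsf a,\mathsf b,\mathsf m$ are smooth functions of $(ew,ew')$, with $\mathsf m=1+O(e)$ and $\mathsf a=1+\frac e2(w_2+w_2')+O(e^2)$.

Let $M_e=K_e-K_0(d)+\frac1{2\pi}\log e-\mathsf b(0)$, and let $\mathcal M_e$ be the operator with this kernel. As a function of $(e,w,d)$,
\begin{equation}\label{eq:M}
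|(e\p_e)^i\p_w^\alpha\p_d^\beta M_e|\lesssim_{i,\alpha,\beta}e\log\tfrac1e\cdot
\begin{cases}1+|\log|d||&\beta=0\\|d|^{-|\beta|}&\beta\ne0.\end{cases}
\end{equation}
Split the gradient of the kernel smoothly at $|d|=\tau\in(0,1]$. For $\eta$ supported in $\DD_4$ this gives
\begin{equation}\label{eq:split}
|\nabla K_0*\eta|_{C^n(\DD_4)}+|\nabla\mathcal M_e\eta|_{C^n(\DD_4)}\lesssim_n\tau|\eta|_{C^n}+\tau^{-n-1}|\eta|_{L^1}.
\end{equation}
The self-induced speed of a ring will be expressed through
\[
\mathcal U(e,\zeta)=\frac1{2e}\iint(\p_{w_2}+\p_{w_2'})K_e(w,w')\,\zeta(w)\zeta(w')\,dw\,dw'.
\]
The derivative here does not act on $d$, so the kernel has only a logarithmic singularity. By \eqref{eq:near}, there is a constant $c_\Xi$ such that, for rearrangements $\zeta$ of $\Xi$ supported in $\DD_2$,
\begin{equation}\label{eq:kelvin}
\mathcal U(e,\zeta)=\tfrac1{4\pi}\big(\log\tfrac1e+c_\Xi\big)+O\big((e+|\zeta-\Xi|_{L^1})\log\tfrac1e\big).
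\end{equation}

\subsection{Tools}
The last inequality in the following lemma uses the idea of \cite{YY}.

\begin{lemma}\label{lem:rearr}
Let $\Xi+\eta$ be a rearrangement of $\Xi$ supported in $\DD_3$, and let $\cJ=\int|w|^2\eta$. Then $|\eta|_{L^1}^2\lesssim\cJ$, and $|\int F\eta|\lesssim|F|_{C^2}\cJ$ for radial $F$. Moreover, for some $c_0>0$,
\[
-\int\Psi_0\eta-\frac12\int\eta\,K_0*\eta\ge c_0\Big(\cJ-\Big|\int w\eta\Big|^2\Big).
\]
\end{lemma}
\begin{proof}
If $E^*$ is the centered disc with the same area as $E$, then $\int_E|w|^2-\int_{E^*}|w|^2\gtrsim|E\triangle E^*|^2$. Integrating over the level sets gives the first bound. For the second, $m(\rho)=\int_{|w|>\rho}\eta$ is nonnegative, $\int F\eta=\int F'm\,d\rho$, and $|F'(\rho)|\lesssim\rho|F|_{C^2}$.

The left side of the last inequality is $\frac12\int\Xi\,K_0*\Xi-\frac12\int(\Xi+\eta)K_0*(\Xi+\eta)$. For small $c_0$, the kernel $K_0(d)+c_0|d|^2$ is radially decreasing on $\DD_6$. By the Riesz rearrangement inequality, its quadratic form at $\Xi$ is at least its value at $\Xi+\eta$. Expanding $|w-w'|^2$ finishes the proof.
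\end{proof}

Let $C^n_\circ$ be the space of $C^n$ functions on $\DD_3$ with zero mean on every circle about the origin.

\begin{lemma}\label{lem:linear}
Let $\mathcal L\phi=\varpi\phi-K_0*(W\phi)$. For $n\ge1$, the map
\[
(\phi,c)\mapsto\Big(\mathcal L\phi-c\cdot w,\ \int wW\phi\Big)
\]
is an isomorphism of $C^n_\circ\times\RR^2$.
\end{lemma}
\begin{proof}
The map is a compact perturbation of an isomorphism, so it suffices to prove injectivity. We have $\mathcal Lw=0$, and $\mathcal L$ is symmetric for the weight $W$. Testing $\mathcal L\phi=c\cdot w$ against $Ww$ therefore gives $c=0$. The angular mode $l\ge1$ of $\phi$ then satisfies
\[
\varpi(\rho)\phi_l(\rho)=\frac1{2l}\int_0^1\Big(\frac{\min(\rho,\rho')}{\max(\rho,\rho')}\Big)^lW(\rho')\phi_l(\rho')\,\rho'd\rho'.
\]
For $l=1$ this equation is solved by $\rho$. Comparing with it gives $\sup|\phi_l|/\rho\le l^{-1}\sup|\phi_l|/\rho$, so $\phi_l=0$ for $l\ge2$. The function $\phi_1/\rho$ equals an average of itself over $(0,1)$ with positive weights, so it is constant. Thus $\phi$ is linear, and $\int wW\phi=0$ forces $\phi=0$.
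\end{proof}

\section{The approximate solutions}\label{sec:approx}

Our approximate solutions consist of finitely many rings. They solve the Euler equation exactly, apart from a short push given to the smallest ring.

\subsection{The setup}
Let $k_0<N$ be even. The rings are indexed by $k_0\le k\le N$ and have nominal radii $R_k=e^{-k^2}$. For even $k$ we set
\begin{equation}\label{eq:par}
\delta_k=e^{-k^{5/4}},\qquad t_k=\delta_k^2,\qquad\ell_k=R_k/\delta_k,\qquad V_k=(-1)^{k/2}\ell_k/t_k .
\end{equation}
The last three are a flight time, a flight length and a velocity. Ring $k+1$ has the same $\delta,t,\ell$ as ring $k$, and $V_{k+1}=V_k/2$. The rings $k$ and $k+1$ are \emph{partners} and form a \emph{level}. Levels with smaller indices are called \emph{earlier}. Ring $N$ has no partner.

The aspect ratio $\ep_k$ of a ring is constant on each \emph{generation} $n!\le k<(n+1)!$:
\begin{equation}\label{eq:gen}
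L_k=(n!)^{3/2},\qquad\ep_k=e^{-L_k},\qquad\kappa_k=1/L_k .
\end{equation}
Then $L_k=k^{3/2-o(1)}$ and $\sum_{k\ge k_0}\kappa_k=o(1)$. Each of the quantities
\begin{equation}\label{eq:hier}
\kappa_k,\qquad t_{k+2}/t_k,\qquad e^{-k},\qquad\delta_k,\qquad\ep_k,\qquad R_k
\end{equation}
is eventually smaller than every fixed power of the preceding one.

The circulation, the nominal impulse and the speed law of ring $k$ are
\[
\Gamma_k=\frac{4\pi R_kV_k}{L_k+c_\Xi},\qquad P_k=\frac{\Gamma_kR_k^2}2,\qquad v_k(r)=\frac{\Gamma_k}{4\pi r}\Big(L_k+c_\Xi+\frac32\log\frac r{R_k}\Big).
\]
Thus $v_k(R_k)=V_k$, and $1\le|\Gamma_k|R_k^{-2}\le|V_k|/R_k\le\frac1{10}\delta_k^{-4}$.

\subsection{Auxiliary coordinates}
Let $z_\infty(t)$ be the fluid particle on the axis with $z_\infty(0)=0$. The centroid of ring $k$ in the variables $(z,y)$ is denoted by $(z_k,r_k^2/2)$. We put
\[
Z_k=z_k-z_\infty,\qquad\vr_k=r_k/R_k,\qquad q_k=(Z_k/R_k,\ \vr_k^2/2),\qquad e_k=\ep_k\vr_k^{-3/2}.
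\]
For $\mathsf x=(\mathsf z,\mathsf y)$ and $w\in\RR^2$ define
\[
\Sigma_k\mathsf x=(R_k\mathsf z,R_k^2\mathsf y),\qquad T_kw=q_k+\ep_k(\vr_k^{-1/2}w_1,\ \vr_k^{1/2}w_2).
\]
We write $\xi=\sum\xi_k$ and describe $\xi_k$ by its \emph{core} $\zeta_k$:
\begin{equation}\label{eq:ansatz}
\xi_k\big(t,(z_\infty,0)+\Sigma_kT_kw\big)=\Gamma_k\ep_k^{-2}R_k^{-3}\,\zeta_k(t,w),\qquad\int\zeta_k=1,\quad\int w\zeta_k=0 .
\end{equation}
In the frame of $z_\infty$, the normalized exterior stream function of ring $k$ is
\begin{gather}
\psi_k(t,\mathsf x)=\sum_m\int F_{km}(\mathsf x,T_mw)\,\zeta_m(t,w)\,dw,\label{eq:psi}\\
F_{km}(\mathsf x,\mathsf x')=\Gamma_mR_k^{-3}\Big(\mathbf 1_{m\ne k}\,G(\Sigma_k\mathsf x,\Sigma_m\mathsf x')-R_k^2\mathsf y\,\p_yG(0,\Sigma_m\mathsf x')\Big).\notag
\end{gather}

\subsection{The ring system}
Fix a smooth nondecreasing $\chi$ with $\chi=0$ on $(-\infty,-1]$ and $\chi=1$ on $[0,\infty)$, and let $\chi_k(t)=\chi(t/\delta_k^{20})$. For $\lambda\in[0,1]$ we define the \emph{push} by
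\[
p_N(t)=\lambda\kappa_NV_N\,\chi'(t/t_N-1),\qquad p_k=0\quad\text{for $k<N$}.
\]
It is supported in $[0,t_N]$. For $t\ge-1$ we consider the system
\begin{gather}
\dot q_k=\chi_k\int(\nabla^\perp\psi_k)(T_kw)\,\zeta_k\,dw+\Big(\chi_k\frac{\Gamma_k}{R_k^2\vr_k}\,\mathcal U(e_k,\zeta_k)+\frac{p_k}{R_k}\Big)(1,0),\label{eq:center}\\
\p_t\zeta_k+\Big\{\frac{\Gamma_k\vr_k}{\ep_k^2R_k^2}\big(K_0*\zeta_k+\chi_k\mathcal M_{e_k}\zeta_k\big)+\chi_kh_k+c_k\cdot w,\ \zeta_k\Big\}=0 .\label{eq:core}
\end{gather}
Here $c_k(t)$ is the vector that keeps $\int w\zeta_k$ constant, and
\[
h_k=\ep_k^{-2}\Big(\psi_k(T_kw)-\psi_k(q_k)-\nabla\psi_k(q_k)\cdot(T_kw-q_k)\Big)+\frac{\dot\vr_k}{2\vr_k}w_1w_2 .
\]
At $t=-1$ we prescribe $\zeta_k=\Xi$, $\vr_k=1$ and $Z_k=Z_k^0$. For even $k$,
\begin{equation}\label{eq:data}
Z^0_k=-V_kt_k,\qquad Z^0_{k+1}=-V_{k+1}t_k(1+b_k),\qquad|b_k|\le\tfrac1{100}.
\end{equation}
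The vector $b=(b_{k_0},b_{k_0+2},\dots,b_{N-2})$ is chosen in Section \ref{sec:proof}.

For $t\ge0$, this system is \eqref{eq:axi} in the variables \eqref{eq:ansatz}, except that ring $N$ has the extra axial velocity $p_N$. Indeed, a centroid moves with the mean velocity of its ring. By the symmetry of $G$, the self-induced part of this mean is axial and equals $\Gamma_kr_k^{-1}\mathcal U(e_k,\zeta_k)$. The map $T_k$ has Jacobian $\ep_k^2$, and its time dependence produces a translation and the term $w_1w_2$.

The evolution for $t<0$ is artificial. It prepares the shapes of the cores at $t=0$, and it does not depend on $\lambda$.

\subsection{Basic estimates}
Let $\mathcal Q_k=\{|\mathsf z|\le\delta_k^{-4},\ \frac14\le\mathsf y\le1\}$. Suppose that, for all $k$,
\begin{equation}\label{eq:region}
\Supp\zeta_k\subset\DD_2,\qquad|\vr_k-1|\le\tfrac1{100},\qquad|Z_k|\le3|V_k| .
\end{equation}
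By \eqref{eq:far}, on $\mathcal Q_k\times\mathcal Q_m$ we have
\begin{equation}\label{eq:F}
|\p^\alpha F_{km}|\lesssim_\alpha\delta_{\max(k,m)}^{-8}\min(1,R_m/R_k).
\end{equation}
For $m\ge k$, each of the two terms of $F_{km}$ obeys this bound. For $m<k$, their difference gains a factor $(1+|\mathsf z|)R_k/R_m$ by the mean value theorem. Summing over $m$, we get
\begin{equation}\label{eq:crude}
|\psi_k|_{C^n(\mathcal Q_k)}+|h_k|_{C^n(\DD_4)}+|\dot q_k|\lesssim_n\delta_k^{-10}.
\end{equation}
In particular, $q_k$ changes by $O(\delta_k^{10})$ during negative times.

By \eqref{eq:M} and \eqref{eq:split}, the velocity in \eqref{eq:core} is a locally Lipschitz function of $(q,\zeta)$ from $C^n$ to $C^n$, for every $n\ge0$. The usual iteration for transport equations gives a unique smooth local solution, which depends continuously on $(b,\lambda)$. It can be continued as long as \eqref{eq:region} holds with room to spare and the $C^n$ norms stay bounded. Each $\zeta_k(t)$ is a rearrangement of $\Xi$.

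For $t\ge0$ we also need finer bounds. Let $\sigma_j(z)=\langle(z-z_j)/R_j\rangle^{-1}$, and let $j<m$. The following are immediate from \eqref{eq:far}.
\begin{itemize}
\item[(I1)] Ring $j$ contributes $O(\kappa_j|V_j|\sigma_j(z_m)^3)$ to $\dot z_m$, also when $m=\infty$. It contributes $O(\kappa_j|V_j|R_j^{-1}\sigma_j(z_m)^4)$ to $\dot r_m/r_m$.
\item[(I2)] The contributions of ring $m$ to $\dot z_j$ and $\dot r_j/r_j$ are at most $|P_m/P_j|$ times these two bounds.
\item[(I3)] The contribution of ring $j$ to $\dot Z_m$ is at most
\[
C\kappa_j|V_j|R_j^{-1}(|Z_m|+R_m)\Big(\sigma_j(z_m)^4+\int_0^1\sigma_j(z_\infty+\tau Z_m)^4\,d\tau\Big).
\]
\end{itemize}

\section{Perturbation analysis}\label{sec:pert}

\subsection{The main proposition}
This section proves the following result. We write $t_+=\max(t,0)$.

\begin{proposition}\label{prop:main}
Let $k_0$ be large. For all $N,b,\lambda$, the solution of \eqref{eq:center}--\eqref{eq:data} exists on $[-1,2]$ and satisfies
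\begin{gather}
\Supp\zeta_k\subset\DD_{3/2},\qquad|\zeta_k-\Xi|_{L^1}\le\ep_k^{1/3},\qquad|\zeta_k|_{C^n}\le C_n\ep_k^{-C_n}\quad(n\ge0),\label{eq:cores}\\
\vr_k=1+o(1),\qquad Z_k=Z_k^0+V_kt_++o(1)|V_k|(t_++t_k).\label{eq:centers}
\end{gather}
\end{proposition}

\subsection{The bootstrap assumption}
We assume that the solution exists on $I=[-1,T]$, $T\le2$, and that on $I$, for all $k$,
\begin{equation}\tag{$\dagger$}\label{eq:boot}
\Supp\zeta_k\subset\DD_2,\qquad|\vr_k-1|\le\tfrac1{100},\qquad|Z_k-Z_k^0-V_kt_+|\le\tfrac1{100}|V_k|(t_++t_k).
\end{equation}
This implies \eqref{eq:region}. We will show that \eqref{eq:cores} and \eqref{eq:centers} hold on $I$.

\subsection{Slow functions}
Fix a generation, which we call \emph{current}, and let $\ep$ be its aspect ratio and $k_+$ its largest index. Rings of previous generations are called \emph{old}, and those of subsequent generations \emph{young}.

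We write $X\la Y$ if $X\le C_\sigma\ep^{-\sigma}Y$ for every $\sigma>0$, with constants that are uniform in the generation and in all the parameters. For any fixed $C$, \eqref{eq:gen} gives
\begin{equation}\label{eq:oldyoung}
\delta_m^{-1}\la1\ \text{ for $m\le Ck_+$},\qquad\ep_m^{-1}\la1\ \text{ for old $m$},\qquad\ep_m\le\ep^{300}\ \text{ for young $m$}.
\end{equation}

Let $F$ be a function of $t\in I$, and possibly of other variables. We call $F$ \emph{slow} if $|\p_t^i\p^\alpha F|\la\ep^{-i/2}$ for all $i,\alpha$, where $\p^\alpha$ acts on the other variables. For comparison, a current core rotates at a rate of about $\ep^{-2}$. The symbol $\cO(\ep^j)$ denotes $\ep^j$ times a slow function.

We write $F\in\cS_j$ if there is a slow $\overline F$ with $|\p^\alpha(F-\overline F)|\la\ep^j$ for all $\alpha$. For a Banach space $X$, the class $\cS_j(X)$ is defined in the same way, using the norm of $X$. These classes are stable under products and under composition with smooth functions. Membership in $\cS_0$ is just a bound.

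\begin{lemma}\label{lem:gain}
If $F\in\cS_0(X)$ and $\p_tF\in\cS_j(X)$ with $j\ge0$, then $F\in\cS_{j+1/2}(X)$.
\end{lemma}
\begin{proof}
Let $F_1$ be the primitive of the slow approximation of $\p_tF$ that equals $F$ at $t=-1$. Then $F-F_1$ has Lipschitz constant $\la\ep^j$. Extend it by constants outside $I$, mollify it in time at scale $\ep^{1/2}$, and add $F_1$.
\end{proof}

\subsection{Estimates for one core}
The next lemma says that a core follows slow surroundings with no loss of accuracy. We drop the index of the ring.

\begin{lemma}\label{lem:core}
Assume \eqref{eq:boot}. Consider a current ring with $h,\dot\vr\in\cS_j$, where $0\le j\le25$. Then there is a function $\overline\zeta(t,\vr,w)=\Xi+\cO(\ep)$, supported in $\DD_2$, such that
\[
|\zeta(t)-\overline\zeta(t,\vr(t))|_{L^1}\la\ep^j .
\]
If $j=25$, then also $\Supp\zeta\subset\DD_{3/2}$ and $|\zeta|_{C^n}\la\ep^{-a_n}$, where $a_n$ depends only on $n$.
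\end{lemma}

\begin{proof}
Put $\mu=\ep^2R^2/(\Gamma\vr)$, so that $|\mu|\la\ep^2$ and $|\mu|^{-1}\la\ep^{-2}$. Let $\chi$ now stand for the cutoff $\chi_k$ of this ring, and let $\cK\zeta=K_0*\zeta+\chi\mathcal M_{\ep\vr^{-3/2}}\zeta$. The equation is
\[
\mu\p_t\zeta+\{\cK\zeta+\mu\chi h+\mu c\cdot w,\ \zeta\}=0 .
\]
Let $\overline h$ and $\overline s$ be the slow approximations of $h$ and $\dot\vr$.

\medskip\noindent\textbf{\underline{Part 1: Normal form}}

In this part $\vr\in[\frac12,2]$ is an independent variable. Let $\Phi(t,\vr,\cdot)$ be an area-preserving diffeomorphism equal to the identity outside $\DD_4$. Define compactly supported functions $g^t,g^\vr$ by $\p_t\Phi=D\Phi\,\nabla^\perp g^t$ and $\p_\vr\Phi=D\Phi\,\nabla^\perp g^\vr$. Given a vector $\overline c(t,\vr)$, put $\overline\zeta=\Xi\circ\Phi^{-1}$ and
\[
\mathcal N=\big(\cK\overline\zeta+\mu\chi\overline h+\overline c\cdot w\big)\circ\Phi-\mu(g^t+\overline s\,g^\vr).
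\]
We claim that for each $1\le i\le60$ there are $\Phi=w+\cO(\ep)$, $\overline c=\cO(\ep)$ and a radial $\Psi=\Psi_0+\cO(\ep)$ such that
\begin{equation}\label{eq:normal}
\mathcal N=\Psi+\cO(\ep^i)\ \text{ on $\DD_3$},\qquad\int w\overline\zeta=\cO(\ep^i).
\end{equation}
For $i=1$ we take $\Phi=w$ and $\overline c=0$, and use \eqref{eq:M}.

Suppose that \eqref{eq:normal} holds. Let $F=\cO(\ep^i)$ be supported in $\DD_4$, and let $c'=\cO(\ep^i)$. Compose $\Phi$ on the right with the time-one flow of $\nabla^\perp F$, and add $c'$ to $\overline c$. Let $\phi$ be the angular derivative of $F$. Then $\{F,\Xi\}=-W\phi$ and $\{F,\Psi_0\}=-\varpi\phi$. So, up to errors $\cO(\ep^{i+1})$,
\[
\overline\zeta\ \text{ changes by }\ W\phi,\qquad\mathcal N\ \text{ changes by }\ -\mathcal L\phi+c'\cdot w .
\]
Here we used that $g^t$ and $g^\vr$ change by $\cO(\ep^{i-1/2})$ and carry the factor $\mu$.

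By Lemma \ref{lem:linear}, we can choose $(\phi,c')=\cO(\ep^i)$ to cancel both $\int w\overline\zeta$ and the nonradial part of $\mathcal N$. With $\mathsf R_\theta$ the rotation by $\theta$, take $F=\frac1{2\pi}\int_0^{2\pi}\theta\,\phi\circ\mathsf R_\theta\,d\theta$ on $\DD_3$, and extend it by a fixed linear extension operator. This gives \eqref{eq:normal} for $i+1$.

We stop at $i=60$. The construction is local in time, and $\chi=0$ near $t=-1$. Hence $\Phi=w$ there.

\medskip\noindent\textbf{\underline{Part 2: $L^1$ estimates}}

We now evaluate everything at $\vr=\vr(t)$, and a dot denotes the total time derivative. Then $|\dot\Phi|_{C^2}+|\dot\Psi|_{C^2}\la\ep^{1/2}$. The function $\widetilde\zeta=\zeta\circ\Phi=:\Xi+\eta$ is a rearrangement of $\Xi$ supported in $\DD_3$. It solves
\begin{equation}\label{eq:pulled}
\mu\p_t\widetilde\zeta+\{H,\widetilde\zeta\}=0,\qquad H=\Psi+\widetilde\cK\eta+\gamma\cdot\Phi+E,\qquad\eta(-1)=0 .
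\end{equation}
Here $\gamma=\mu c-\overline c$, and the kernel $\widetilde K$ of $\widetilde\cK$ is that of $\cK$ evaluated at $(\Phi w,\Phi w')$. The error is
\[
E=\mathcal N-\Psi+\mu\chi(h-\overline h)\circ\Phi-\mu(\dot\vr-\overline s)g^\vr,\qquad|E|_{C^n(\DD_3)}\la\ep^{j+2}.
\]

We first bound $\gamma$. Differentiating the constraint $\int\Phi\widetilde\zeta=0$ gives
\[
\int\{H,\Phi\}\widetilde\zeta=-\mu\int\dot\Phi\,\widetilde\zeta,\qquad\text{where}\quad\Big|\int\dot\Phi\,\widetilde\zeta\Big|\la\ep^{1/2}|\eta|_{L^1}+\ep^{59}
\]
by \eqref{eq:normal}. We have $\{\gamma\cdot\Phi,\Phi\}=(\gamma_2,-\gamma_1)$ and $|\nabla\widetilde\cK\eta|_{L^1(\DD_3)}\lesssim|\eta|_{L^1}$. Also $\int\{\Psi,F\}\Xi=0$ for every $F$, because $\Psi$ and $\Xi$ are radial. It follows that
\begin{equation}\label{eq:gamma}
|\gamma|\la|\eta|_{L^1}+\ep^{j+2},\qquad\Big|\int\{H,E\}\widetilde\zeta\Big|\la\ep^{j+2}\big(|\eta|_{L^1}+\ep^{j+2}\big).
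\end{equation}

Now let
\[
\cH=-\int\Psi\eta-\frac12\int\eta\,\widetilde\cK\eta,\qquad\cJ=\int|w|^2\eta .
\]
By \eqref{eq:M}, $|\widetilde K-K_0|+|\frac d{dt}\widetilde K|\la\ep^{1/2}(1+|\log|w-w'||)$. Splitting at $|w-w'|=\ep^{60}$ shows that
\[
\iint(1+|\log|w-w'||)\,|\eta(w)||\eta(w')|\la|\eta|_{L^1}^2+\ep^{60}.
\]
The constraint and \eqref{eq:normal} give $|\int w\eta|\la\ep|\eta|_{L^1}+\ep^{60}$. Hence Lemma \ref{lem:rearr} yields
\begin{equation}\label{eq:coercive}
\cJ\lesssim\cH+\ep^{59}.
\end{equation}
Since $\int H\p_t\widetilde\zeta=0$, we have
\[
\dot\cH=-\int\dot\Psi\eta-\frac12\int\eta\Big(\frac d{dt}\widetilde\cK\Big)\eta-\gamma\cdot\int\dot\Phi\,\widetilde\zeta+\mu^{-1}\int\{H,E\}\widetilde\zeta .
\]
Lemma \ref{lem:rearr} and \eqref{eq:gamma} bound the right side:
\[
|\dot\cH|\la\ep^{1/2}\cJ+\ep^j\cJ^{1/2}+\ep^{2j}.
\]
We integrate over $I$, use \eqref{eq:coercive} and absorb the first term. This gives $\sup_I\cJ\la\ep^{2j}$, and hence $|\eta|_{L^1}\la\ep^j$.

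\medskip\noindent\textbf{\underline{Part 3: $C^n$ estimates}}

Let $j=25$, and let $\varphi_t$ be the flow of $\mu^{-1}\nabla^\perp\Psi$ starting at $t=-1$. It rotates each circle about the origin, so $|\varphi_t^{\pm1}|_{C^n}\la\ep^{-2n}$. The function $\widehat\zeta=\widetilde\zeta\circ\varphi_t$ is transported by
\[
\mathbf v=\mu^{-1}\nabla^\perp\big((H-\Psi)\circ\varphi_t\big).
\]
By \eqref{eq:split} and Part 2, $|\nabla(H-\Psi)|_{C^n}\la\tau|\eta|_{C^n}+\tau^{-n-1}\ep^{25}$. Taking $\tau=\ep^{4n+5}$, we obtain
\begin{equation}\label{eq:v}
|\mathbf v|_{C^n}\la\ep\big(1+|\widehat\zeta|_{C^n}\big)+\ep^{21-2n-(n+1)(4n+5)}.
\end{equation}
For $n=1$ the last term equals $\ep$. A continuity argument therefore gives $|\widehat\zeta|_{C^1}\lesssim1$ and $|\mathbf v|_{C^1}\la\ep$. In particular $\Supp\widehat\zeta\subset\DD_{5/4}$, and so $\Supp\zeta\subset\DD_{3/2}$.

For larger $n$, we insert \eqref{eq:v} in the transport estimate
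\[
|\widehat\zeta(t)|_{C^n}\lesssim_n1+\int_{-1}^t\big(|\mathbf v|_{C^1}|\widehat\zeta|_{C^n}+|\mathbf v|_{C^n}|\widehat\zeta|_{C^1}\big)
\]
and apply Gronwall's inequality. Undoing $\varphi_t$ and $\Phi$ costs a further power of $\ep$ that depends only on $n$.
\end{proof}

\subsection{Estimates for all the cores}
The surroundings of a core are made of the other rings, so their slowness must be proved too. We gain it half a power of $\ep$ at a time.

\begin{lemma}\label{lem:cores}
Under \eqref{eq:boot}, the bounds \eqref{eq:cores} hold on $I$.
\end{lemma}
\begin{proof}
Fix a current generation. For $j\in\{0,\frac12,\dots,25\}$ let $n_j=2^{60-2j}k_+$. Consider the following statement, in which all cores are viewed as functions supported in $\DD_2$.
\begin{itemize}
\item[$(A_j)$] We have $q_m\in\cS_j$ for $m\le n_j$. The current cores lie in $\cS_{(j-1/2)_+}(L^1)$. The old cores lie in $\cS_j((C^1)^*)$.
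\end{itemize}

Assume $(A_j)$. If $F\in\cS_j$ and $m\le n_j$, then
\begin{equation}\label{eq:average}
\int F(T_mw)\zeta_m\,dw=F(q_m)+\ep_m\int\frac{F(T_mw)-F(q_m)}{\ep_m}\,\zeta_m\,dw\in\cS_j .
\end{equation}
Indeed, the quotient lies in $\cS_j$. For current $m$ the factor $\ep_m$ supplies the missing half power, and for young $m$ it makes the last term negligible.

We apply this to \eqref{eq:psi}, using \eqref{eq:F} and \eqref{eq:oldyoung}. The rings beyond $n_j$ contribute $O(\ep^{100})$ to $\psi_m$ when $m\le n_j/2$. So $\psi_m\in\cS_j$ for these $m$. By \eqref{eq:average} again, the integral in \eqref{eq:center} lies in $\cS_j$. The remaining terms of \eqref{eq:center} are axial. Hence
\begin{equation}\label{eq:imply}
(A_j)\quad\Longrightarrow\quad\dot\vr_m,\ h_m\in\cS_j\ \text{ for $m\le k_+$}.
\end{equation}

\medskip\noindent\textbf{\underline{Part 1: The $L^1$ bound}}

The velocity in an old core is $\la1$ by \eqref{eq:oldyoung}, so its time derivative lies in $\cS_0((C^1)^*)$. Together with \eqref{eq:crude} and Lemma \ref{lem:gain}, this proves $(A_{1/2})$. By \eqref{eq:imply} and Lemma \ref{lem:core}, $|\zeta_k-\Xi|_{L^1}\la\ep^{1/2}$ for current $k$. The generation was arbitrary, so $|\zeta_k-\Xi|_{L^1}\le\ep_k^{1/3}$ for all $k$. By \eqref{eq:kelvin},
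\begin{equation}\label{eq:speed}
\Gamma_kr_k^{-1}\mathcal U(e_k,\zeta_k)=v_k(r_k)+O(\ep_k^{1/4}R_k)\qquad\text{for all $k$}.
\end{equation}

\medskip\noindent\textbf{\underline{Part 2: Induction on the generations}}

Assume that $|\zeta_m|_{C^{60}}\le\ep_m^{-a_{60}-1}$ for all old $m$. We prove $(A_j)$ by induction on $j$, with the old cores in the smaller class $\cS_j(C^{60-2j})$. The case $j=0$ follows from \eqref{eq:oldyoung}.

Suppose that the claim holds for some $j<25$. By \eqref{eq:imply} and Lemma \ref{lem:core}, the current cores lie in $\cS_j(L^1)$. Hence $\mathcal U(e_m,\zeta_m)\in\cS_j$ for old and current $m$. For young $m\le n_j$ the same follows from \eqref{eq:speed}. So $\dot q_m\in\cS_j$ for $m\le n_j/2=n_{j+1/2}$. For old $m$, the coefficients in \eqref{eq:core} are $\la1$, and that equation gives $\p_t\zeta_m\in\cS_j(C^{59-2j})$. Lemma \ref{lem:gain} now yields the claim for $j+\frac12$.

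From $(A_{25})$, \eqref{eq:imply} and Lemma \ref{lem:core}, we obtain $\Supp\zeta_k\subset\DD_{3/2}$ and $|\zeta_k|_{C^n}\la\ep^{-a_n}$ for current $k$ and all $n$. The old generations entered only through the assumed $C^{60}$ bound, so the constants are the same for every generation. For large $k_0$ we recover $|\zeta_k|_{C^{60}}\le\ep^{-a_{60}-1}$, which closes the induction.
\end{proof}

\subsection{Estimates for the centers}

\begin{lemma}\label{lem:centers}
Under \eqref{eq:boot}, the bounds \eqref{eq:centers} hold on $I$. For $0\le t\le\min(T,2t_k)$,
\begin{equation}\label{eq:mono}
\dot Z_k=V_k(1+o(1)),\qquad\dot Z_m=o(1)V_k\quad\text{for $m$ in a later level}.
\end{equation}
At these times, the levels earlier than that of $k$ contribute $O(1)$ to $\dot r_m/r_m$, and $O(|Z_m|+R_m)$ to $\dot Z_m$, for all $m\ge k$. Finally,
\begin{equation}\label{eq:pass}
\int_0^{T_+}|V_j|\,\sigma_j(z_m)^3\,dt\lesssim R_j\qquad\text{for $j<m\le\infty$}.
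\end{equation}
\end{lemma}
\begin{proof}
Let $t\ge0$ lie outside $[t_j/2,2t_j]$. By \eqref{eq:boot}, $z_j$ is then at distance $\gtrsim|V_j|(t+t_j)$ from its partner, and from the segment spanned by $z_\infty$ and the later levels. At such points
\[
\kappa_j|V_j|R_j^{-1}\sigma_j^4\lesssim\delta_j^3/t_j=\delta_j .
\]
Summing (I1) and (I3) over $j$ proves the claim on earlier levels. By (I1) and (I2), the remaining rings contribute $O(\kappa_k|V_k|)$ to $\dot Z_k$ and $\dot Z_m$. So does the push. With \eqref{eq:speed}, this gives \eqref{eq:mono} with $v_k(r_k)$ in place of $V_k$.

Hence, for $m>j$, the difference $z_j-z_m$ is monotone on $[0,2t_j]$, with speed $\gtrsim|V_j|$. Afterwards its modulus is $\gtrsim|V_j|t$. This proves \eqref{eq:pass}. When $m$ is in a later level, the same argument applies with $z_\infty+\tau Z_m$, $0\le\tau\le1$, in place of $z_m$.

Now (I1), (I2) and \eqref{eq:pass} give $|\log\vr_k|\lesssim\sum_j\kappa_j=o(1)$. So $v_k(r_k)=V_k(1+o(1))$, and \eqref{eq:mono} follows. Using (I3) for the earlier levels, we have for all $t\ge0$
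\[
|\dot Z_k-V_k|\le o(1)|V_k|+\Lambda(t)(|Z_k|+R_k),\qquad\int\Lambda\,dt\lesssim\sum_j\kappa_j=o(1).
\]
Since $|Z_k|+R_k\lesssim|V_k|(t+t_k)$, integration gives \eqref{eq:centers}.
\end{proof}

\subsection{Proof of main proposition}
The assumption \eqref{eq:boot} holds with room to spare at $t=-1$. For large $k_0$, Lemmas \ref{lem:cores} and \ref{lem:centers} improve each of its conditions and bound all the $C^n$ norms. By continuity, the solution extends to $[-1,2]$. Proposition \ref{prop:main} follows, and Lemma \ref{lem:centers} holds with $T=2$.\qed

\section{Triple encounters}\label{sec:triple}

Fix an even $k\le N-2$ and write $A=k$, $B=k+1$, $C=k+2$. By \eqref{eq:centers} and \eqref{eq:mono}, there is a unique $t^*\in(0,2t_k)$ with $z_B(t^*)=z_C(t^*)$, and $t^*=t_k(1+b_k+o(1))$. The \emph{impact parameter}
\[
\beta_k=\operatorname{sign}(V_k)\,\frac{z_C(t^*)-z_A(t^*)}{R_A}
\]
depends continuously on $(b,\lambda)$. We call the encounter a \emph{hit} if $|\beta_k|\le2$, and a \emph{miss} otherwise. Put
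\[
\alpha=R_B/R_A=e^{-2k-1},\qquad\theta=\kappa_k^2\alpha,\qquad\varsigma_k=\theta\,|P_C/P_A| .
\]
From \eqref{eq:par} we have
\begin{equation}\label{eq:ratios}
|V_C/V_A|\le\alpha^{3/2},\qquad|P_{m+1}/P_m|\le\alpha^3\ \text{ for $m\ge k$},\qquad\varsigma_k\ge e^{-20k}.
\end{equation}
In the two proofs below we assume that $V:=V_A>0$; the other case follows by reflection in $z$. We write $\kappa,\delta,\ell$ for $\kappa_k,\delta_k,\ell_k$.

\subsection{The outgoing speed}

\begin{lemma}\label{lem:out}
At time $2t_k$,
\[
Z_A=V_At_k+O(\varsigma_k\ell_k),\qquad v_A(r_A)=V_A\Big(1+\varsigma_k\big(16\pi^2f'(\beta_k)+o(1)\big)\Big).
\]
\end{lemma}
\begin{proof}
We work on $[0,2t_k]$. In the interactions among $A,B,C$ we replace each core by its centroid. By \eqref{eq:hier}, the resulting errors are smaller than any power of $\alpha$. The same holds for the error in \eqref{eq:speed}, for the drift during negative times, and, by Lemma \ref{lem:centers}, for the effect of the earlier levels. Let
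\[
\mathfrak s(t)=\sigma_A(z_B)^3+\sigma_A(z_C)^3+\sigma_B(z_C)^3 .
\]
Then $\mathfrak s\lesssim\delta^3$ at both endpoints, and $\int V\mathfrak s\,dt\lesssim R_A$.

\medskip\noindent\textbf{\underline{Part 1: The radius of $C$}}

For $j\in\{A,B\}$ put $x_j=z_C-z_j$ and $U_j(x)=\Gamma_jr_j^{-1}f(x/r_j)$. Unless an argument is shown, $U_j$ and its $x$-derivative $U_j'$ are evaluated at $x_j$, and $v_j$ at $r_j$. By \eqref{eq:far}, (I2) and \eqref{eq:ratios}, we have $\dot x_j=-v_j+U_j+d_j$, where
\[
d_A=U_B+O(\alpha^{3/2}V),\qquad d_B=U_A(x_A)-U_A(x_A-x_B)+O(\alpha^{3/2}V).
\]
Write $\doteq$ for equality up to a function whose $L^1$ norm in time is $O(\alpha^{3/2})$. Using also \eqref{eq:pass},
\[
\tfrac d{dt}\log r_A^2\doteq0,\qquad\tfrac d{dt}\log r_B^2\doteq-U_A'(x_A-x_B),\qquad\tfrac d{dt}\log r_C^2\doteq-U_A'-U_B' .
\]
To remove the effect of the two separate passages, we introduce
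\[
\Theta=\log\big(\vr_C^2\,(1-U_A/v_A)(1-U_B/v_B)\big).
\]
A direct computation gives
\[
\frac d{dt}\log\Big(1-\frac{U_j}{v_j}\Big)=U_j'-\frac{d_jU_j'+\dot r_jv_j\p_{r_j}(U_j/v_j)}{v_j-U_j},
\]
and $r_jv_j\p_{r_j}(U_j/v_j)=-x_jU_j'+O(\kappa U_j)$. Therefore
\[
\dot\Theta\doteq-\frac{U_A'U_B}{v_A-U_A}-\frac{\big(U_A(x_A)-U_A(x_A-x_B)\big)U_B'+\frac12U_A'(x_A-x_B)\big(x_BU_B'+O(\kappa U_B)\big)}{v_B-U_B}.
\]
The two denominators are $V(1+o(1))$ and $\frac V2(1+o(1))$, and $\dot x_B=-\frac V2(1+o(1))$. The functions $U_B$ and $x_BU_B'$ are integrable in $x_B$ and live at the scale $R_B\ll R_A$. By \eqref{eq:mono}, $x_A=\beta_kR_A+O(|x_B|)$. We integrate in the variable $x_B$ and find that $\int|\dot\Theta|\,dt\lesssim\theta$, and that
\[
\Theta(2t_k)-\Theta(0)=-\frac{2\Gamma_Af'(\beta_k)}{R_A^2V^2}\int_\RR(U_B+3xU_B')\,dx+o(\theta)=\theta\big(32\pi^2f'(\beta_k)+o(1)\big).
\]
In the last step we used $\int U_B=-\int xU_B'=\Gamma_B$ and $\Gamma_A\Gamma_B=(8\pi^2+o(1))\kappa^2R_AR_BV^2$. The errors are uniform in $\beta_k\in\RR$, because $\langle\sigma\rangle f''(\sigma)$ is bounded.

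Let $\pi_j=\Gamma_jr_j^2/2$ and $\Delta_j=\pi_j-P_j$. We have shown that
\begin{equation}\label{eq:DC}
|\Delta_C(t)|\lesssim|P_C|(\theta+\mathfrak s(t)),\qquad\Delta_C(2t_k)=\theta P_C\big(32\pi^2f'(\beta_k)+o(1)\big).
\end{equation}

\medskip\noindent\textbf{\underline{Part 2: The recoil of $A$}}

Let $E_j$ be the function of $\pi_j$ with derivative $v_j$ that vanishes at $P_j$. Then $E_j=V_j\Delta_j(1+o(1))$. With sums over the triple, put
\[
\mathcal E=\sum_jE_j+\sum_{i<j}\Gamma_i\Gamma_j\,G\big((z_i,r_i^2/2),(z_j,r_j^2/2)\big).
\]
The second sum is $O(V|P_B|\mathfrak s)$. Up to a common translation, which does not affect $\mathcal E$,
\[
\dot z_j=\p_{\pi_j}\mathcal E+\mathsf q_j,\qquad\dot\pi_j=-\p_{z_j}\mathcal E+\mathsf p_j .
\]
Apart from negligible errors, $\mathsf p_j$ and $\mathsf q_j$ come from the rings $m>C$ and from the push. By (I2), \eqref{eq:pass} and \eqref{eq:ratios},
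\[
\int|\mathsf p_j|\,dt\lesssim\alpha^{3/2}|P_C|,\qquad|\mathsf q_j|\lesssim\alpha^{3/2}V|P_C/P_j| .
\]
Also $|\p_{\pi_j}\mathcal E|\lesssim V$ and $\int|\p_{z_j}\mathcal E|\,dt\lesssim|P_j|$. So $\sum\pi_j$ and $\mathcal E/V$ are constant up to $O(\alpha^{3/2}|P_C|)$. Modulo errors $O(\alpha^{3/2}|P_C|+|P_B|\mathfrak s)$, this reads
\[
\Delta_A+\Delta_B+\Delta_C=0,\qquad(1+o(1))\Delta_A+(\tfrac12+o(1))\Delta_B+o(1)\Delta_C=0 .
\]
Solving, we get
\[
\Delta_A=(1+o(1))\Delta_C+O\big(\alpha^{3/2}|P_C|+|P_B|\mathfrak s\big).
\]
Now $v_A/V-1=-(\frac12+o(1))\Delta_A/P_A$ and $P_C/P_A<0$. The formula for $v_A$ follows from \eqref{eq:DC}.

We also obtain $\int|v_A-V|\,dt\lesssim\varsigma_k\ell+R_A$. By \eqref{eq:pass} and Lemma \ref{lem:centers}, all other contributions to $Z_A$ add up to $O(R_A)$. Since $R_A=\delta\ell\ll\varsigma_k\ell$, the formula for $Z_A$ follows.
\end{proof}

\subsection{A necessary condition for a hit}

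\begin{lemma}\label{lem:hit}
If $|\beta_k|\le2$, then
\begin{equation}\label{eq:hit}
Z_C(2t_C)+v_C(r_C(2t_C))\,\big((1-b_k)t_k-2t_C\big)=-b_kV_kt_k+O(\delta_k^{1/2}\ell_k).
\end{equation}
\end{lemma}
\begin{proof}
At time $t^*$, the rings $A,B,C$ are within $2R_A$ of one another. By \eqref{eq:centers}, $Z_m(t^*)=V_mt^*(1+o(1))$ for $m\ge C$. Since $V_C<0$, it follows that $z_m(t^*)>z_C(t^*)$ for $m>C$.

Let $t'=t^*-\delta^{1/2}t_k$, and follow the rings backward using \eqref{eq:mono}. On $[0,t']$, the rings $A$ and $B$ are at distance $\gtrsim V(t^*-t)\ge\delta^{-1/2}R_A$ from each other and from every ring $m\ge C$. For $t\ge2t_C$, ring $C$ is at distance $\gtrsim|V_C|t$ from every ring $m>C$.

By (I1), (I2) and Lemma \ref{lem:centers}, $\log r_A$ and $\log r_B$ therefore vary by $O(\delta^{3/2})$ on $[0,t']$. The same holds for $\log r_C$ on $[2t_C,t']$. The induced displacements are $O(R_A)$ by \eqref{eq:pass}, and all displacements during $[t',t^*]$ are $O(\delta^{1/2}\ell)$. Thus, up to $O(\delta^{1/2}\ell)$,
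\begin{gather*}
Z_A(t^*)=V(t^*-t_k),\qquad Z_B(t^*)=\tfrac V2\big(t^*-(1+b_k)t_k\big),\\
Z_C(t^*)=Z_C(2t_C)+v_C(r_C(2t_C))(t^*-2t_C).
\end{gather*}
Equating the first two gives $t^*=(1-b_k)t_k+O(\delta^{1/2}t_k)$. Equating the first and the third gives \eqref{eq:hit}.
\end{proof}

\section{Proof of Theorems \ref{thm:main} and \ref{thm:limit}}\label{sec:proof}

\subsection{Hits and misses}
Fix $k_0$ large. By \eqref{eq:centers}, on the faces $b_k=\pm\frac1{100}$ of the parameter cube we have
\[
\beta_k=\mp\big(\tfrac1{100}+o(1)\big)\delta_k^{-1}.
\]
So, by the Poincar\'e-Miranda theorem, for each $N$ there is a $b$ such that
\[
\beta_k=1\quad\text{for all even $k\le N-2$, when $\lambda=0$}.
\]
We fix this $b$. For any quantity $X$, let $[X]$ denote the difference between its values for $\lambda=1$ and for $\lambda=0$.

\begin{proposition}\label{prop:miss}
For $\lambda=1$, every encounter is a miss. For all even $k\le N-2$,
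\begin{equation}\label{eq:gap}
\big|[v_k(r_k(2t_k))]\big|\ge\varsigma_k|V_k| .
\end{equation}
\end{proposition}
\begin{proof}
We have $|f'(1)|>\frac14$, while $|f'(\beta)|<\frac1{10}$ for $|\beta|\ge2$. So a miss at level $k$ implies \eqref{eq:gap}, by Lemma \ref{lem:out}.

Suppose that some encounter is a hit for $\lambda=1$, and take the largest such $k$. Let $C=k+2$. Then \eqref{eq:hit} holds for both values of $\lambda$, with the same $b_k$. Subtracting,
\begin{equation}\label{eq:contra}
[Z_C(2t_C)]+[v_C(r_C(2t_C))]\,\big((1-b_k)t_k-2t_C\big)=O(\delta_k^{1/2}\ell_k).
\end{equation}

\medskip\noindent\textbf{\underline{Case 1: $C=N$}}

By Lemma \ref{lem:centers} and \eqref{eq:pass}, at time $2t_N$ we have
\[
\vr_N=1+O(t_N),\qquad Z_N=V_Nt_N(1+\lambda\kappa_N)+O(R_N).
\]
So the first term of \eqref{eq:contra} has size $\sim\kappa_N\ell_N\ge e^{-5k}\ell_k$, while the second is $O(t_N\ell_k)$. This contradicts \eqref{eq:hier}.

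\medskip\noindent\textbf{\underline{Case 2: $C<N$}}

The encounter of level $C$ is a miss. By \eqref{eq:gap}, the second term of \eqref{eq:contra} has size $\gtrsim\varsigma_C|V_C|t_k\ge e^{-30k}\ell_k$. By Lemma \ref{lem:out}, the first is $O(\varsigma_C|V_C|t_C)$, and $t_C=o(1)t_k$. This again contradicts \eqref{eq:hier}.
\end{proof}

\subsection{Passage to the limit}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $u^{N,\lambda}=\sum_ku^{(k)}$ be the velocity on $[0,2]\times\RR^3$, where $u^{(k)}$ is generated by ring $k$. It is a smooth solution of the Euler equation for $t\ge t_N$, and $u^{N,\lambda}(0)$ does not depend on $\lambda$.

By \eqref{eq:ansatz} and \eqref{eq:cores}, the vorticity $\omega^{(k)}$ of $u^{(k)}$ is supported in a ball of radius $2R_k$, and $|\nabla^n\omega^{(k)}|\le C_n\ep_k^{-C_n}R_k^{-n}$. It has zero mean, so $u^{(k)}$ decays like $|x|^{-3}$. Rescaling the Biot-Savart law to the unit ball gives
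\begin{equation}\label{eq:sob}
|u^{(k)}(t)|_{W^{s,p}}\le C_{s,p}\,\ep_k^{-C_s}R_k^{1+\frac3p-s}\le C_{s,p}\exp\Big(C_sk^{3/2}-\big(1+\tfrac3p-s\big)k^2\Big)
\end{equation}
for $s\ge0$ and $1<p<\infty$. This is summable in $k$ when $s<1+\frac3p$.

For each fixed $k$, the vorticities $\omega^{(k)}$ are bounded in $C^1_tC^n_x$ for all $n$, uniformly in $N$ and $\lambda$. Their supports lie in a fixed ball, and $z_\infty$ is uniformly Lipschitz. By the Arzel\`a-Ascoli theorem and \eqref{eq:sob}, every sequence $u^{N,\lambda_N}$ with $N\to\infty$ has a subsequence that converges ring by ring, and in $C([0,2];W^{s,p})$ for all exponents in \eqref{eq:reg}.

The limit solves the Euler equation. Its rings accumulate only at the point $z_\infty(t)$ of the axis, so it is smooth in space elsewhere. By \eqref{eq:sob}, any given $H^s$ norm with $s<\frac52$ is as small as we wish when $k_0$ is large.

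Fix a sequence of $N$ along which both $u^{N,0}$ and $u^{N,1}$ converge, and let $u_0$ be the limit of their common initial values. Let $\mathcal F$ be the set of all limit points of $u^{N,\lambda_N}$ along this sequence, for all choices of $\lambda_N\in[0,1]$. Every element of $\mathcal F$ has initial value $u_0$ and satisfies \eqref{eq:reg}.

Given $\tau>0$, choose an even $k\ge k_0$ with $2t_k\le\tau$. The radius $r_k(2t_k)$ is determined by $u(2t_k)$, since ring $k$ is the part of the vorticity in $\{R_k/2<r<2R_k\}$. By \eqref{eq:gap}, its limits for $\lambda=0$ and for $\lambda=1$ are different. It depends continuously on $\lambda$, so each value strictly between these limits is attained by some $\lambda_N$ for all large $N$. Different values give elements of $\mathcal F$ that differ at time $2t_k$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:limit}]
Let $u=\lim u^{N,\lambda_N}$. The fields $u^{N,\lambda_N}(t+t_N)$ are smooth solutions of \eqref{eq:euler} on $[0,1]$, and they lie in every $H^n$. They converge to $u$ in $C([0,1];H^s)$ for all $s<\frac52$.

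For any such Euler solution, the Navier-Stokes solution with the same data is smooth on $[0,1]$ when $\nu$ is small, and converges to it in $C([0,1];H^3)$ as $\nu\to0$ \cite{Con}. It remains to choose $\nu_N$ small enough.
\end{proof}

\subsection{Sharpness}
Let $u,u'\in L^\infty_tH^{\frac52}$ solve \eqref{eq:euler} with the same data, and let $X=|u-u'|_{L^2}^2$. Both fields are bounded, and $|\nabla u|_{L^p}\le Cp$ for $2\le p<\infty$. The energy estimate gives $\dot X\le CpX^{1-1/p}$, so $X(t)\le(Ct)^p$. Letting $p\to\infty$ shows that $X=0$ for $t<1/C$, and iteration gives $u=u'$.

\begin{thebibliography}{99}

\bibitem{ABC} D. Albritton, E. Bru\`e and M. Colombo, \emph{Non-uniqueness of Leray solutions of the forced Navier-Stokes equations}, Ann. of Math. 196 (2022).

\bibitem{BL} J. Bourgain and D. Li, \emph{Strong ill-posedness of the incompressible Euler equation in borderline Sobolev spaces}, Invent. Math. 201 (2015).

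\bibitem{BMNV} T. Buckmaster, N. Masmoudi, M. Novack and V. Vicol, \emph{Intermittent convex integration for the 3D Euler equations}, Ann. of Math. Studies 217, Princeton, 2023.

\bibitem{CX} Q. Chen and Y. Xie, \emph{Vortex ring expansion mechanism for strong ill-posedness of the Navier-Stokes equations}, arXiv:2612.03927.

\bibitem{Choi} H. Choi, \emph{Nonuniqueness of solutions to 2D incompressible Euler equations with unbounded vorticity}, arXiv:2610.37653.

\bibitem{Coi} M. P. Coiculescu, \emph{Non-uniqueness of weak solutions to the unforced two-dimensional Euler equations with vorticity in $L^1\cap L^p$, Part I}, arXiv:2610.30655.

\bibitem{Con} P. Constantin, \emph{Note on loss of regularity for solutions of the 3-D incompressible Euler and related equations}, Comm. Math. Phys. 104 (1986).

\bibitem{Dan} R. Danchin, \emph{Axisymmetric incompressible flows with bounded vorticity}, Russian Math. Surveys 62 (2007).

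\bibitem{DRS} S. Daneri, E. Runa and L. Sz\'ekelyhidi Jr., \emph{Non-uniqueness for the Euler equations up to Onsager's critical exponent}, Ann. PDE 7 (2021).

\bibitem{DPMW} J. D\'avila, M. del Pino, M. Musso and J. Wei, \emph{Leapfrogging vortex rings for the three-dimensional incompressible Euler equations}, Comm. Pure Appl. Math. 77 (2024).

\bibitem{DS} C. De Lellis and L. Sz\'ekelyhidi Jr., \emph{On admissibility criteria for weak solutions of the Euler equations}, Arch. Ration. Mech. Anal. 195 (2010).

\bibitem{GS} T. Gallay and V. \v{S}ver\'ak, \emph{Vanishing viscosity limit for axisymmetric vortex rings}, Invent. Math. 237 (2024).

\bibitem{HQSZ1} T. Y. Hou, X. Qin, P. Song and W. Zhang, \emph{Nonuniqueness of the 2D Euler evolutions with $L^1\cap L^p$ vorticity}, arXiv:2610.40553.

\bibitem{HQSZ2} T. Y. Hou, X. Qin, P. Song and W. Zhang, \emph{A sharp uniqueness-nonuniqueness dichotomy for neutral vortex arrays in 2D Euler equations}, arXiv:2610.40552.

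\bibitem{HQSZ3} T. Y. Hou, X. Qin, P. Song and W. Zhang, \emph{A viscous cascade construction of nonunique Leray-Hopf solutions to the unforced 3D Navier-Stokes equations}, arXiv:2611.06117.

\bibitem{HWY} T. Y. Hou, Y. Wang and C. Yang, \emph{Nonuniqueness of Leray-Hopf solutions to the unforced incompressible 3D Navier-Stokes equation}, arXiv:2509.25116.

\bibitem{JMO} I.-J. Jeong, L. Mart\'inez-Zoroa and W. S. O\.za\'nski, \emph{Instantaneous continuous loss of Sobolev regularity for the 3D incompressible Euler equation}, arXiv:2508.06333.

\bibitem{KP} T. Kato and G. Ponce, \emph{Commutator estimates and the Euler and Navier-Stokes equations}, Comm. Pure Appl. Math. 41 (1988).

\bibitem{Lan} O. E. Lanford III, \emph{Time evolution of large classical systems}, Lecture Notes in Physics 38, Springer, 1975.

\bibitem{Lor} E. N. Lorenz, \emph{The predictability of a flow which possesses many scales of motion}, Tellus 21 (1969).

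\bibitem{Luo} X. Luo, \emph{Illposedness of incompressible fluids in supercritical Sobolev spaces}, arXiv:2404.07813.

\bibitem{Pal} S. Palasek, \emph{Non-uniqueness in the Leray-Hopf class for a dyadic Navier-Stokes model}, arXiv preprint, 2024.

\bibitem{PL} J. P\'erez Laraudogoitia, \emph{A beautiful supertask}, Mind 105 (1996).

\bibitem{Vis} M. Vishik, \emph{Instability and non-uniqueness in the Cauchy problem for the Euler equations of an ideal incompressible fluid, Parts I and II}, arXiv:1805.09426 and arXiv:1805.09440.

\bibitem{YY} X. Yan and Y. Yao, \emph{Sharp stability for the interaction energy}, Arch. Ration. Mech. Anal. 246 (2022).

\bibitem{Yud} V. I. Yudovich, \emph{Uniqueness theorem for the basic nonstationary problem in the dynamics of an ideal incompressible fluid}, Math. Res. Lett. 2 (1995).

\end{thebibliography}

\end{document}
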